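# Knots in homology spheres that are not topologically concordant to knots in $S^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Levine found a knot in the boundary of a smooth contractible 4-manifold that bounds no PL disk in any smooth homology ball. We prove the topological version, with arbitrarily large genus. This answers a question of Hom, Levine and Lidman and disproves a conjecture of Davis. We also show that the topological homology concordance group modulo knots in $S^3$ contains $\mathbb Z^\infty$, and we give a winding number one pattern none of whose satellites is topologically slice. The obstruction is a finite-dimensional parity theorem for flat $SO(3)$ connections on topological 4-manifolds.

## 1. Introduction

Homology spheres are integral, and knots are tame and oriented.

### Previous results

Extending work of Akbulut [Ak], Levine [Le] found a smooth contractible 4-manifold and a knot in its boundary that bounds no PL disk in any smooth rational homology ball. He deduced this from the existence of a winding number one pattern whose satellites are never smoothly slice. Thus the quotient $\widehat{\mathcal C}_{\mathbb Z}/\mathcal C_{\mathbb Z}$ of the smooth homology concordance group by knots in $S^3$ is nonzero. The best later results are these.

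- Hom, Levine and Lidman [HLL] showed that the quotient is infinitely generated and contains $\mathbb Z$.
- Zhou [Z1] found a $\mathbb Z^\infty$ subgroup, and Dai, Hom, Stoffregen and Truong [DHST] found a $\mathbb Z^\infty$ summand. Zhou [Z2] realized such a summand in the boundary of one contractible manifold.
- Hom, Stoffregen and Zhou [HSZ] showed that the least genus of a PL surface in a smooth homology ball is unbounded, using knots in manifolds of the form $M\#-M$.

All of these use Heegaard Floer homology and concern smooth 4-manifolds.

Let $\widehat{\mathcal C}^{\rm top}$ be the group of knots in homology spheres, modulo locally flat concordance in topological homology cobordisms. Let $\mathcal C^{\rm top}$ be the subgroup represented by knots in $S^3$. The introduction of [HLL] asks whether the two are equal, and Davis [D2, Conjecture 1.1] conjectured that they are. They are indistinguishable modulo every term of the solvable filtration [D1] and of the Whitney tower filtrations [DOP, D2]. To my knowledge, no nonzero element of $\widehat{\mathcal C}^{\rm top}/\mathcal C^{\rm top}$ was known.

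### New results

A *cobordism* between knots in homology spheres will mean a connected, oriented, locally flat surface joining them in a compact topological $\mathbb Z/2$-homology cobordism. This allows all integral homology cobordisms. Define
$$g^{\rm top}_{PL}(Y,K)=\text{the least genus of a cobordism from $(Y,K)$ to any knot in }S^3 .$$

Suppose $K$ bounds, in a topological $\mathbb Z/2$-homology ball, a connected oriented surface that is locally flat away from finitely many cones on knots. Then this surface has genus at least $g^{\rm top}_{PL}(Y,K)$. To see this, delete neighbourhoods of the cone points and of arcs in the surface joining them.

**Theorem A.** *For every $g$ there are a smooth compact contractible 4-manifold $X$ and a knot $J\subset\partial X$ with $g^{\rm top}_{PL}(\partial X,J)\ge g$.*

**Theorem B.** *Let $p_1,\dots,p_n,q\ge2$ be pairwise coprime, with $n\geq 2$. Let $K$ be the singular fibre of order $q$ in $Y=\Sigma(p_1,\dots,p_n,q)$. Suppose that $q\ge p_1\cdots p_n-1$, or that $n=p_1=2$. Then $g^{\rm top}_{PL}(Y,K)\ge\lfloor n/2\rfloor$.*

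For example, the singular fibres of odd order in $\Sigma(2,3,5)$, $\Sigma(2,5,7)$ and $\Sigma(2,3,13)$ are counterexamples to Davis's conjecture. The last two manifolds bound Mazur manifolds [AK].

**Theorem C.** *For odd $r\ge3$, let $K_r$ be the core of $+1$ surgery on the right-handed torus knot $T_{2,r}$. The knots $K_r$ are linearly independent in $\widehat{\mathcal C}^{\rm top}/\mathcal C^{\rm top}$. Every class in their span is represented by a knot in the boundary of a smooth contractible 4-manifold.*

**Theorem D.** *There is a pattern $P\subset S^1\times D^2$ of winding number one such that, for every knot $J\subset S^3$, the satellite $P(J)$ bounds no locally flat disk in any topological $\mathbb Z/2$-homology ball. In particular, $P$ does not act surjectively on the topological knot concordance group.*

The proofs count modulo 2, so they do not cover topological rational homology balls whose first homology has even order. The fibre of order 13 in $\Sigma(2,3,13)$ is also obstructed in all smooth rational homology balls, by the $d$-invariant argument in [HLL, §1].

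### Method

The exterior of a singular fibre has a family of $SO(3)$ representations that starts at an abelian representation and ends where the meridian is trivial. We show that such a family persists across any cobordism of small genus. A knot in $S^3$ cannot carry it.

Several ideas have precedents. The arcs of representations of torus knot groups are due to Klassen [Kl]. Discarding half of a system of equations that is isotropic for a quadratic form follows Borisov–Joyce [BJ] and Oh–Thomas [OT]. It imitates the fact that an anti-self-dual connection of charge zero is flat. The final count of reducibles resembles that of Fintushel–Stern [FS]. Our argument uses only Poincaré duality, so it needs no smooth structure.

## 2. A parity theorem

Let $G=SO(3)$, and let $T\subset G$ be the circle of rotations $R_\theta$ about a fixed axis. The centralizer of $R_\pi$ is a copy of $O(2)$ with identity component $T$. Every other nontrivial element of $T$ has centralizer $T$.

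Give the Lie algebra $\mathfrak g$ of skew matrices an invariant inner product. Under $T$ it splits as $\mathbb R\oplus\mathbb C$, with $R_\theta$ acting on $\mathbb C$ by $e^{i\theta}$. A homomorphism $\chi$ with image in $T$ is called a *character*. It defines a local system $\mathbb C_\chi$. All dimensions are real dimensions, and $e$ denotes Euler characteristic.

**Theorem 2.1.** *Let $X$ be a compact connected oriented topological 4-manifold with*
$$\partial X=(S\times S^1)\sqcup L_1\sqcup\dots\sqcup L_m,$$
*where $S$ is a closed connected oriented surface and the $L_j$ are lens spaces. Put the base point on $S\times S^1$, and let $\mu$ be the class of the $S^1$ factor. Assume:*

1. *$b_1(X)=0$, and $H^2(X,\partial X;\mathbb R)\to H^2(X;\mathbb R)$ is zero;*
2. *$\mu$ generates $H_1(X;\mathbb Z/2)$;*
3. *$e(X)<0$.*

*Let $Z$ be the space of homomorphisms $\rho:\pi_1X\to G$ such that $\rho(\pi_1(S\times S^1))\subset T$, $\rho(\mu)\ne1$, and $\rho$ is nontrivial on every $\pi_1L_j$. Then each compact connected component of $Z$ contains an even number of characters.*

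We do not divide by conjugation. There are finitely many characters because $b_1(X)=0$. The space $Z$ is semialgebraic, so its components are open and closed. For the proof, fix a compact component $Z_0$ that contains a character.

### 2.1. A finite model

Compact manifolds have finite homotopy type [KS]. So we may replace $(X,\partial X)$ by a homotopy equivalent finite simplicial pair, for which we keep the same notation. It satisfies Poincaré–Lefschetz duality with local coefficients. Order its vertices, and let $z=\sum z_\sigma\sigma$ be a relative 4-cycle representing the fundamental class. Choose a maximal tree that meets each component of $\partial X$ in a maximal tree.

A *connection* $a$ assigns $a_{ij}\in G$ to each oriented edge, with $a_{ji}=a_{ij}^{-1}$. We put $a_{ii}=1$. It is *flat* on a triangle $ijk$ if $a_{ij}a_{jk}a_{ki}=1$.

Let $M$ be the set of connections that equal $1$ on the tree, are flat on $\partial X$, and have boundary holonomy as in the definition of $Z$. It is a smooth manifold, being the product of:

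- an open subset of the torus $\operatorname{Hom}(\pi_1(S\times S^1),T)$;
- for each $L_j$, a finite union of nontrivial conjugacy classes of $G$, each an $S^2$ or an $\mathbb{RP}^2$;
- a copy of $G$ for each edge outside both $\partial X$ and the tree.

The flat connections in $M$ form $Z$.

Conjugation by $R_\pi$ defines an involution $\iota$ of $M$. A fixed point in $Z$ takes values in $O(2)$. Its composite with $O(2)\to\mathbb Z/2$ kills $\mu$, so is trivial by (2). Hence **the fixed points of $\iota$ in $Z$ are exactly the characters**. In particular, $\iota$ preserves $Z_0$.

Let $C^k$ be the Euclidean space of $\mathfrak g$-valued functions on $k$-simplices that vanish on $\partial X$. List the vertices of each simplex in increasing order. For any $a\in M$, define $d_a:C^2\to C^3$ and a quadratic form $q_a$ on $C^2$ by
$$(d_af)_{ijkl}=\operatorname{Ad}(a_{ij})f_{jkl}-f_{ikl}+f_{ijl}-f_{ijk},$$
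$$q_a(f)=\sum_{\sigma=ijkln}z_\sigma\,\langle f_{ijk},\operatorname{Ad}(a_{ik})f_{kln}\rangle .$$
When $a$ is flat, $d_a$ is the differential in the complex computing $H^*(X,\partial X;\mathfrak g_a)$, where $\mathfrak g_a$ is the adjoint local system. On cocycles, $q_a$ is then the cup square evaluated on the fundamental class.

For $a$ near $Z$, define the curvature $F(a)\in C^2$ by
$$F(a)_{ijk}=\log(a_{ij}a_{jk}a_{ki}).$$
Its zero set is $Z$. All these constructions are $\iota$-equivariant, with $\iota$ acting on cochains by $\operatorname{Ad}(R_\pi)$.

### 2.2. Curvature is asymptotically isotropic

**Lemma 2.2.** *Suppose $a^\nu\in M\setminus Z$ converges to $a\in Z$, and $F(a^\nu)/|F(a^\nu)|\to f$. Then $d_af=0$ and $q_a(f)=0$.*

*Proof.* **Step 1: the cocycle condition.** Let $a'\in M$ be near $a$, and put $\varepsilon=|F(a')|$. On a simplex $\sigma$ with first vertex $0$, set
$$b_{ij}=\log(a'_{0i}a'_{ij}a'_{j0}).$$
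Then $b_{ji}=-b_{ij}$, $b_{0i}=0$, and $b_{ij}=F(a')_{0ij}$ for $0<i<j$. Thus $b=O(\varepsilon)$. Writing $\delta$ for the ordinary coboundary, we have
$$\operatorname{Ad}(a'_{0i})F(a')_{ijk}=\log(e^{b_{ij}}e^{b_{jk}}e^{b_{ki}})=(\delta b)_{ijk}+O(\varepsilon^2).$$
Let $f^\sigma_{ijk}=\operatorname{Ad}(a_{0i})f_{ijk}$. This is $f$ written in a flat trivialization over $\sigma$. Along the given sequence,
$$\delta b^\nu/\varepsilon_\nu\longrightarrow f^\sigma. \tag{2.1}$$
So $\delta f^\sigma=0$ for every $\sigma$, which says that $d_af=0$.

**Step 2: a vector bundle.** Let $v$ be the number of vertices. Realize $X$ as the set of unit vectors $\phi\in\mathbb R^v$ with nonnegative coordinates whose support spans a simplex. The barycentric coordinates are $s_i=\phi_i^2$.

Consider the symmetric $3v\times3v$ matrix with blocks $\phi_i\phi_ja'_{ij}$, a block being zero if $\phi_i\phi_j=0$. Over $\sigma$, conjugation by the constant orthogonal block matrix $\operatorname{diag}(a'_{0i})$ changes these blocks to $\phi_i\phi_je^{b_{ij}}$. When $b=0$ this matrix is the rank three projection $\Phi\Phi^{\mathsf T}$, where $\Phi$ is the column of blocks $\phi_iI$.

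So for $a'$ near $a$, the eigenspaces with eigenvalue greater than $1/2$ form a rank three subbundle of $X\times\mathbb R^{3v}$. On each closed simplex it depends smoothly on $(\phi,a')$. Give it the connection defined by orthogonal projection, let $\Omega$ be its curvature, and put
$$\mathcal I(a')=\int_z\langle\Omega\wedge\Omega\rangle .$$
The integrand is pulled back from a closed Chern–Weil form on the Grassmannian. If $a'$ is flat on $\sigma$, then $b=0$, and $\Phi$ is a frame with connection form $\Phi^{\mathsf T}d\Phi=0$. So $\Omega$ vanishes on $\sigma$. In particular, $\mathcal I(a)=0$.

**Step 3: $\mathcal I(a')=0$.** Join $a$ to $a'$ by a short smooth path in $M$, and apply the same construction over $X\times[0,1]$. By Stokes' theorem, $\mathcal I(a')-\mathcal I(a)$ is, up to sign, the integral of $\langle\Omega\wedge\Omega\rangle$ over $\partial z\times[0,1]$.

Every connection on the path is flat on $\partial X$. So over $\partial X\times[0,1]$ the curvature has the form $dt\wedge\eta$, and its square vanishes. Hence $\mathcal I(a')=0$.

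**Step 4: the leading term of $\Omega$.** Work over $\sigma$ after the conjugation of Step 2. The matrix is $\Phi\Phi^{\mathsf T}+B+O(\varepsilon^2)$, where $B_{ij}=\phi_i\phi_jb_{ij}$. Antisymmetry in $i,j$ gives $\Phi^{\mathsf T}B\Phi=0$.

Let $\Pi$ be the spectral projection onto our subbundle. First order perturbation theory shows that the orthonormal frame $\Psi=\Pi\Phi(\Phi^{\mathsf T}\Pi\Phi)^{-1/2}$ equals $\Phi+B\Phi+O(\varepsilon^2)$. Its blocks are
$$\Psi_i=\phi_i\Big(I+\sum_js_jb_{ij}\Big)+O(\varepsilon^2).$$
The frame is smooth in $(\phi,b)$, so the estimate also holds for its derivatives in $\phi$. The connection form is therefore
$$\Psi^{\mathsf T}d\Psi=\sum_{i<j}b_{ij}(s_i\,ds_j-s_j\,ds_i)+O(\varepsilon^2)=\mathcal W(b)+O(\varepsilon^2).$$
Here $\mathcal W$ is Whitney's map from cochains to forms, which satisfies $d\mathcal W=\mathcal W\delta$. Thus $\Omega=\mathcal W(\delta b)+O(\varepsilon^2)$. By (2.1) and Step 3,
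$$0=\lim_\nu\frac{\mathcal I(a^\nu)}{\varepsilon_\nu^2}=\sum_\sigma z_\sigma\int_\sigma\langle\mathcal Wf^\sigma\wedge\mathcal Wf^\sigma\rangle .$$

The right side is the cup square of $[f]$ evaluated on $z$, by the multiplicative simplicial de Rham theorem [Du]. Indeed, integrating wedge products of Whitney forms gives a natural cochain product. By acyclic models it is naturally chain homotopic to the Alexander–Whitney product. The homotopy is defined simplex by simplex, so it applies with flat coefficients and relative to $\partial X$. Hence $q_a(f)=0$. ∎

### 2.3. Discarding equations

For $a\in Z$, let $b_\pm(a)$ be the positive and negative indices of the cup product form on $H^2(X,\partial X;\mathfrak g_a)$. Put
$$r_\pm(a)=\operatorname{rank}d_a+b_\pm(a).$$
For $a\in M$ and $t>0$, put $Q_{a,t}(f)=q_a(f)-t|d_af|^2$.

**Lemma 2.3.** *For $a\in Z$, the negative index of $Q_{a,t}$ is at most $r_-(a)$, with equality for large $t$. The function $r_-$ is locally constant on $Z$.*

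*Proof.* A negative definite subspace for $Q_{a,t}$ meets $\ker d_a$ in dimension at most $b_-(a)$. This gives the upper bound.

For equality, take the sum of a maximal $q_a$-negative subspace of $\ker d_a$ and a complement of $\ker d_a$. On its unit sphere, the open sets $\{Q_{a,t}<0\}$ increase with $t$ and cover. By compactness, one of them is the whole sphere.

Negative definiteness is an open condition, so $r_-$ is lower semicontinuous. Replacing $q_a$ by $-q_a$ shows the same for $r_+$. It therefore suffices to show that $r_++r_-$ is constant.

Let $h^i=\dim H^i(X,\partial X;\mathfrak g_a)$ and $c^i=\dim H^i(\partial X;\mathfrak g_a)$. By duality, $\dim H^i(X;\mathfrak g_a)=h^{4-i}$, and $b_++b_-$ is the rank of $H^2(X,\partial X;\mathfrak g_a)\to H^2(X;\mathfrak g_a)$. The exact sequence of the pair gives
$$b_++b_-=h^0-h^4+c^0-h^1+h^3-c^1+h^2 .$$
Counting dimensions in the cochain complex in degrees at least 3 gives $\operatorname{rank}d_a=\text{const}-h^3+h^4$. Therefore
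$$r_++r_-=\text{const}+\sum_i(-1)^ih^i+c^0-c^1 .$$

The alternating sum equals $3e(X,\partial X)$. Each lens space contributes $1$ to $c^0$ and $0$ to $c^1$. On $S\times S^1$ the local system is $\mathbb R\oplus\mathbb C_\chi$ with $\chi(\mu)\ne1$, and the second summand is acyclic by the Künneth formula. So $c^0$ and $c^1$ are constant. ∎

Let $r$ be the value of $r_-$ on $Z_0$. The sets of $a\in Z_0$ for which $Q_{a,t}$ has negative index $r$ are open, increase with $t$, and cover $Z_0$. So one $t$ works on all of $Z_0$. Fix it, and regard $Q_a=Q_{a,t}$ as a symmetric operator.

By compactness there is $\kappa>0$ such that, on $Z_0$, the lowest $r$ eigenvalues of $Q_a$ are at most $-2\kappa$ and the others are nonnegative. On a small invariant open neighbourhood $U$ of $Z_0$ in $M$, the eigenvalues below $-\kappa$ therefore define a smooth equivariant subbundle $N\subset U\times C^2$ of rank $r$.

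Let $\mathcal O=N^\perp$. Let $s$ be the equivariant section of $\mathcal O$ obtained by projecting $F$ orthogonally.

**Lemma 2.4.** *After shrinking $U$, we have $s^{-1}(0)=Z_0$.*

*Proof.* We may assume $U\cap Z=Z_0$. If the lemma fails, there are non-flat $a^\nu\to a\in Z_0$ with $F(a^\nu)\in N_{a^\nu}$. A subsequence of the normalized curvatures converges to a unit vector $f\in N_a$. Then $Q_a(f)<0$, whereas Lemma 2.2 gives $Q_a(f)=0$. ∎

### 2.4. The section at a character

Let $\chi\in Z_0$ be a character. Split $T_\chi M=T_+\oplus T_-$ and $\mathcal O_\chi=\mathcal O_+\oplus\mathcal O_-$ into eigenspaces of $\iota$.

The cochain complex splits as $C^*_{\mathbb R}\oplus C^*_{\mathbb C}$, with coefficients $\mathbb R$ and $\mathbb C_\chi$. The involution acts on these summands by $+1$ and $-1$. The form $Q_\chi$ splits too, so $N_\chi=N_{\mathbb R}\oplus N_{\mathbb C}$.

Let $\beta_\pm$ be the indices of the cup product form with coefficients in $\mathbb C_\chi$. The form with coefficients in $\mathbb R$ is zero by (1). The upper bound of Lemma 2.3 applies to each summand and is attained by their sum. So it is attained by each:
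$$\dim N_{\mathbb R}=\operatorname{rank}(d_\chi|C^2_{\mathbb R}),\qquad \dim N_{\mathbb C}=\operatorname{rank}(d_\chi|C^2_{\mathbb C})+\beta_- . \tag{2.2}$$

**Lemma 2.5.** *The derivative $ds_\chi:T_+\to\mathcal O_+$ is an isomorphism, and*
$$\dim T_--\dim\mathcal O_-=-e(X)+\tfrac12(\beta_--\beta_+).$$

*Proof.* The space $T_+$ consists of the real 1-cochains on $X$ that vanish on the tree and are closed on $\partial X$. On it, $dF_\chi=\delta$. This map is injective because $H^1(X;\mathbb R)=0$.

By (1), every relative real 2-cocycle is the coboundary of an absolute cochain, which can be chosen to vanish on the tree. So the image of $T_+$ is $\ker(d_\chi|C^2_{\mathbb R})$. The form $Q_\chi$ vanishes on this kernel, so the kernel meets $N_{\mathbb R}$ trivially. By (2.2) the two spaces are complementary. This proves the first claim.

Let $n_i$ be the number of $i$-simplices not in $\partial X$. The tree has $n_0+m$ edges outside $\partial X$. Each lens space and each factor $G$ of $M$ contributes 2 to $\dim T_-$. So
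$$\dim T_-=2m+2(n_1-n_0-m)=\dim C^1_{\mathbb C}-\dim C^0_{\mathbb C}.$$

Now write $h^i=\dim H^i(X,\partial X;\mathbb C_\chi)$. The boundary is $\mathbb C_\chi$-acyclic, since $\chi$ is nontrivial on $\mu$ and on each $\pi_1L_j$. Duality gives
$$h^0=h^4=0,\qquad h^1=h^3,\qquad h^2=\beta_++\beta_- .$$
Hence $2e(X)=h^2-2h^1$.

Let $\ell$ be the rank of the differential $C^1_{\mathbb C}\to C^2_{\mathbb C}$. Then $\dim T_-=\ell+h^1$, and (2.2) gives $\dim\mathcal O_-=\ell+h^2-\beta_-$. The difference is $h^1-\beta_+$, which equals the stated expression. ∎

### 2.5. Proof of Theorem 2.1

Reversing the orientation of $X$ exchanges $\beta_+$ and $\beta_-$. So we may assume from the start that $\beta_-\ge\beta_+$ at one character of $Z_0$. By (3) and Lemma 2.5,
$$D=\dim U-\operatorname{rank}\mathcal O>0 .$$
The first part of that lemma then gives $\dim T_--\dim\mathcal O_-=D$ at every character of $Z_0$.

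Near each character, choose an equivariant chart and an equivariant trivialization of $\mathcal O$. Add to $s$ a small linear map $T_-\to\mathcal O_-$, multiplied by an invariant bump function, so that the derivative at the character becomes surjective. This does not change $s$ on the fixed set of $\iota$.

The zeros at which the new section is not transverse form a compact set on which $\iota$ acts freely. By transversality on the quotient, a further equivariant perturbation, compactly supported away from the fixed set, makes the section transverse.

Its zero set is a closed $D$-manifold with a smooth involution. The fixed points are exactly the characters in $Z_0$. Let $k$ be their number. We finish with an argument of Conner and Floyd [CF]. Remove invariant balls around the fixed points and take the quotient. The result is a compact manifold whose boundary is $k$ copies of $\mathbb{RP}^{D-1}$. Let $w$ be the mod 2 cohomology class of its double cover. Then $w^{D-1}$ evaluates to $1$ on each boundary component and to $0$ on the whole boundary. So $k$ is even. ∎

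## 3. Representations across a cobordism

Let $K$ be a knot in a homology sphere $Y$, with exterior $E$, meridian $\mu$ and Seifert longitude $\lambda$. Say that $K$ has *type* $(p_1,\dots,p_n;q)$ if filling $E$ along $p\mu+q\lambda$ gives a connected sum of lens spaces $L_1\#\cdots\#L_n$. Here $|\pi_1L_i|=p_i\ge2$ and $p=p_1\cdots p_n$.

Call an integer $k$ *isolated* if $0<k<p$, no $p_i$ divides $k$, and $k'=k$ is the only solution of
$$0<k'<p,\qquad k'\equiv k \pmod q,\qquad k'\equiv\pm k\pmod{p_i}\ \text{ for each } i. \tag{3.1}$$
The signs may depend on $i$. We need two cases.

- **(I)** If $|q|\ge p-1$, then $k=1$ is isolated.
- **(II)** If $n=p_1=2$ and $|q|\ge3$, then $k=p_2-2$ is isolated. Indeed, $p_2$ and $q$ are odd, the only other candidate is $p_2+2$, and $q\nmid4$.

Let $\Sigma\subset W$ be a cobordism from $K$ to a knot $K'$ with exterior $E'$ and longitude $\lambda'$. By [FQ, §9.3], $\Sigma$ has a normal bundle, which is trivial. Its exterior $V$ has boundary $E\cup(\Sigma\times S^1)\cup E'$. Take the base point, and the paths to $\partial E$ and $\partial E'$, in $\Sigma\times S^1$. Then $\mu$ is also the meridian of $K'$.

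**Proposition 3.1.** *Suppose $K$ has type $(p_1,\dots,p_n;q)$, the integer $k$ is isolated, and $\Sigma$ has genus $g$ with $2g<n-1$. Put $\alpha_0=2\pi k/p$. Then there are a connected set $\mathcal R\subset\operatorname{Hom}(\pi_1V,G)$ and a continuous function $\alpha:\mathcal R\to(0,2\pi)$ such that:*

- *(a) every $\rho\in\mathcal R$ satisfies $\rho(\mu)=R_\alpha$ and $\rho(\lambda)=\rho(\lambda')=R_{-(p/q)(\alpha-\alpha_0)}$;*
- *(b) $\mathcal R$ contains a character with $\alpha=\alpha_0$;*
- *(c) the interval $\alpha(\mathcal R)$ has $0$ or $2\pi$ as an endpoint.*

*Proof.* **Step 1: the homology of $V$.** With coefficients in $\mathbb Q$ or $\mathbb Z/2$ we have $H_*(W,Y)=0$. Mayer–Vietoris gives
$$H_*(\Sigma\times S^1,K\times S^1)\cong H_*(V,E)\oplus H_*(\Sigma,K).$$
So with these coefficients $H_*(V,E)$ is concentrated in degree 2. There it has dimension $2g$ and is spanned by tori $\gamma\times S^1$, with $\gamma$ a closed curve in $\Sigma$.

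It follows that $e(V)=2g$ and that $H_1(V,E;\mathbb Z)$ is finite of odd order. The tori are absolute cycles, so $H_1(E;\mathbb Z)\to H_1(V;\mathbb Z)$ is injective.

In $H_1(\Sigma\times S^1)$, the class $\lambda-\lambda'$ is a multiple of $\mu$. Both longitudes vanish in $H_1(V)$, where $\mu$ has infinite order. Hence $\lambda=\lambda'$ in $H_1(\Sigma\times S^1)$.

**Step 2: the manifold $X$.** Let $\Lambda$ be the cobordism from $\bigsqcup L_i$ to $\#L_i$ made of $n-1$ one-handles. Then $e(\Lambda)=1-n$, and $H_1(\Lambda)=\mathbb Z/p$ is generated by $\mu$. Since $E\subset\#L_i$, we can form $X_1=\Lambda\cup_EV$.

Choose a subsurface $\Sigma_1\subset\operatorname{int}\Sigma$ of genus $g$ with one boundary circle, and put the base point on $\partial\Sigma_1\times S^1$. The boundary of $X_1$ consists of the $L_i$ and one further component. Remove the interior of $\Sigma_1\times S^1$ from that component, and double $X_1$ along what remains of it. Call the result $X$.

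The boundary of $X$ consists of $2n$ lens spaces and $S\times S^1$, where $S$ is the double of $\Sigma_1$ and has genus $2g$. The doubling region is connected, contains $\mu$, and has Euler characteristic zero. Therefore
$$e(X)=2(1-n+2g)<0 .$$
Also $\mu$ has finite order in $H_1(X)$, and $H_1(X)/\langle\mu\rangle$ is a quotient of $H_1(V,E)^{\oplus2}$, so has odd order. Thus $b_1(X)=0$, and $\mu$ generates $H_1(X;\mathbb Z/2)$.

Since $\partial X$ has $2n+1$ components, $b_3(X)=\dim H^1(X,\partial X;\mathbb R)=2n$. The Euler characteristic then gives $b_2(X)=4g+1$. The injection $H^1(\partial X;\mathbb R)\to H^2(X,\partial X;\mathbb R)$ is between spaces of dimension $4g+1$, so it is onto. Hence the next map, to $H^2(X;\mathbb R)$, is zero. All hypotheses of Theorem 2.1 hold.

**Step 3: choosing a component.** On the space $Z$ of that theorem, define $\alpha\in(0,2\pi)$ by $\rho(\mu)=R_\alpha$.

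The character $\mu\mapsto R_{\alpha_0}$ of $E$ extends over $\Lambda$. It extends over $V$ because $H_1(E)\to H_1(V)$ is injective and $T$ is divisible. So it extends over $X_1$, and then over $X$ by folding. The number of characters of $X$ with $\alpha=\alpha_0$ is therefore $|H_1(X)/\langle\mu\rangle|$, which is odd.

The group $\pi_1L_i$ has a generator $x_i$ homologous to $(p/p_i)\mu$. Each of these characters sends $x_i$, in either copy of $L_i$, to $R_{2\pi k/p_i}\ne1$. So they all lie in $Z$. Choose a component $Z_0$ containing an odd number of them.

**Step 4: formula (a) holds on $Z_0$.** The group $\rho(\pi_1(\Sigma\times S^1))$ centralizes $\rho(\mu)$, so it lies in $O(2)$. It lies in $T$ at a character, and hence on all of $Z_0$ by connectedness. By Step 1, $\rho(\lambda)=\rho(\lambda')\in T$.

Since $\mu^p\lambda^q=1$ in $\pi_1X$, the continuous function
$$\rho\longmapsto\rho(\lambda)R_{(p/q)(\alpha-\alpha_0)}$$
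takes values in the $q$-th roots of unity in $T$. It equals $1$ at the chosen characters, so it equals $1$ on $Z_0$.

**Step 5: $Z_0$ is not compact.** Let $\chi$ be any character in $Z_0$. Then $\alpha(\chi)=2\pi k'/p$ for some $0<k'<p$. Since $\chi(\lambda)=1$, formula (a) gives $k'\equiv k\pmod q$. The rotation angle of $\rho(x_i)$ takes finitely many values, so it is constant on $Z_0$. This gives $k'\equiv\pm k\pmod{p_i}$. Thus $k'$ solves (3.1), and $k'=k$.

So $Z_0$ contains an odd number of characters in total. By Theorem 2.1 it is not compact.

For each $\eta>0$, the subset $\{\eta\le\alpha\le2\pi-\eta\}$ of $Z$ is compact. Here we use that the trivial representation of a finite group is isolated. Since $Z_0$ is closed in $Z$, the interval $\alpha(Z_0)$ must approach $0$ or $2\pi$. Let $\mathcal R$ be the set of restrictions to $\pi_1V$ of the elements of $Z_0$. ∎

## 4. Proofs of Theorems B and C

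We use a standard rigidity lemma; compare [Kl].

**Lemma 4.1.** *Let $J$ be a knot in a homology sphere, with group $\Gamma$ and meridian $\mu$.*

1. *Let $\rho_0:\Gamma\to G$ be abelian, with $\rho_0(\mu)=R_\alpha$ and $\Delta_J(e^{i\alpha})\neq0$. Then every representation near $\rho_0$ is abelian.*
2. *If $J\subset S^3$, then every representation with $\rho(\mu)$ sufficiently close to $1$ is abelian.*

*Proof.* (1) If $\rho_0$ is trivial, the space of cocycles $Z^1(\Gamma;\mathfrak g)=\operatorname{Hom}(\Gamma,\mathfrak g)$ has dimension 3. Otherwise, the condition on the Alexander polynomial gives $H^1(\Gamma;\mathbb C_{\rho_0})=0$, and the dimension is again $1+2=3$.

By the implicit function theorem, the representations near $\rho_0$ lie in a 3-dimensional submanifold of a product of copies of $G$. The abelian representations already form a 3-manifold $\operatorname{Hom}(\mathbb Z,G)$ through $\rho_0$. So the two agree near $\rho_0$.

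(2) Otherwise, by compactness, a sequence of non-abelian representations converges to one that kills $\mu$. The limit is trivial, since $\mu$ normally generates $\Gamma$. This contradicts (1), because $\Delta_J(1)=\pm1$. ∎

**Theorem 4.2.** *If $(Y,K)$ has type $(p_1,\dots,p_n;q)$ and an isolated integer exists, then $g^{\rm top}_{PL}(Y,K)\ge\lfloor n/2\rfloor$.*

*Proof.* Otherwise there is a cobordism of genus $g$ to a knot in $S^3$ with $2g<n-1$. Apply Proposition 3.1. By (c) and Lemma 4.1(2), we have $\rho(\lambda')=1$ for a whole open interval of values of $\alpha$. This contradicts (a), since $p/q\ne0$. ∎

**Proof of Theorem B.** The exterior of $K$ is Seifert fibred over a disk, with singular fibres of orders $p_1,\dots,p_n$. Filling it along the regular fibre gives a connected sum of lens spaces of these orders [He]. The regular fibre meets the meridian of $K$ exactly $q$ times. So $K$ has type $(p_1,\dots,p_n;\pm q)$. Apply Theorem 4.2 with (I) or (II). ∎

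**Proof of independence in Theorem C.** Let $m$ be the meridian of $T_{2,r}$ in $S^3$. The knot $K_r$ has the same exterior $E$ and the same longitude $\lambda$, and its meridian is $\mu=m\lambda$. The regular fibre is the central element
$$m^{2r}\lambda=\mu^p\lambda^q,\qquad p=2r,\quad q=1-2r .$$
So $K_r$ has type $(2,r;1-2r)$, and $k=1$ is isolated by (I). Its Alexander polynomial is $(t^r+1)/(t+1)$.

Suppose a nontrivial combination $\sum c_jK_j$ is concordant to a knot $J\subset S^3$. Let $r$ be the largest index with $c_r\ne0$. We may assume that $c=c_r>0$. Then $K_r$ is concordant to
$$K'=J\ \#\ (c-1)(-K_r)\ \#\ \mathop{\#}_{j<r}(-c_j)K_j .$$
Take $\mathcal R$ from Proposition 3.1, with $g=0$ and $\alpha_0=\pi/r$.

We claim that $\alpha(\mathcal R)=(0,\pi/r]$. By (a), the restriction of each $\rho\in\mathcal R$ to $\pi_1E$ factors through the quotient by the fibre. This quotient is
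$$\langle x,y\mid x^2=y^r=1\rangle,$$
and the generators can be chosen so that $m=xy$.

Write $|\cdot|\in[0,\pi]$ for rotation angle, which satisfies the triangle inequality. We have $|\rho(x)|=\pi$ at the character in (b), and hence on all of $\mathcal R$. Since $r$ is odd, $|\rho(y)|\le\pi-\pi/r$. So $|\rho(m)|\ge\pi/r$. On the other hand, (a) gives
$$\rho(m)=\rho(\mu\lambda^{-1})=R_\gamma,\qquad\gamma=\frac\pi r-\frac{\alpha-\alpha_0}{2r-1}.$$
So $\alpha$ takes no value slightly greater than $\alpha_0$. The claim follows from (b) and (c).

Now restrict $\rho\in\mathcal R$ to the groups of the summands of $K'$. They share the meridian $\mu$, and $\lambda'$ is the product of their longitudes. These longitudes commute with $\mu$, so $\rho$ sends them into $T$. There are three kinds of summand.

- **A summand $\pm K_j$ with $j<r$.** Its Alexander polynomial has no zero $e^{i\alpha}$ with $0<\alpha\le\pi/r$. The set of $\rho\in\mathcal R$ that are abelian on this summand is closed, open by Lemma 4.1(1), and nonempty by (b). So its longitude always maps to $1$.
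- **The summand $J$.** Its longitude maps to $1$ when $\alpha$ is small, by Lemma 4.1(2).
- **A copy of $-K_r$, with longitude $\lambda_i$.** The element $h_i=\mu^p\lambda_i^{-q}$ is central in its group. If $\rho(h_i)^2\ne1$, the image of that group lies in a circle, so $\rho(\lambda_i)=1$. Otherwise $\rho(\lambda_i)^{2q}=\rho(\mu)^{2p}$.

For small $\alpha$ we obtain
$$\rho(\mu)^{-2p}=\rho(\lambda)^{2q}=\rho(\lambda')^{2q}=\rho(\mu)^{2pl}$$
for some $0\le l\le c-1$. Thus $2p(l+1)\alpha\in2\pi\mathbb Z$. This is impossible when $0<\alpha<\pi/(pc)$. ∎

## 5. Boundaries of smooth contractible manifolds

We use the following theorem of Davis, Orson and Park [DOP, Theorem 1.1]: *every link in a homology sphere $Y$ is freely homotopic to a link that bounds disjoint locally flat disks in a contractible topological 4-manifold with boundary $Y$.*

**Proposition 5.1.** *Every class in $\widehat{\mathcal C}^{\rm top}$ is represented by a knot in the boundary of a smooth compact contractible 4-manifold.*

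*Proof.* Given $(Y,K)$, choose a Heegaard splitting $Y=H\cup H'$, of genus $d$ say. By general position we may assume that $K\subset\operatorname{int}H'$. Let $w\subset\operatorname{int}H'$ be a $d$-component link whose components represent a free basis of $\pi_1H'$.

By the cited theorem, isotopies and crossing changes in $Y$ turn $w$ into a link that is slice in a contractible manifold $\Delta$. Each crossing change is a finger move along an arc. The arc can be pushed off a spine of $H$, and so into $H'$. Thus, after a homotopy inside $H'$, we may assume that $w$ itself is slice in $\Delta$.

Attach 2-handles to $H'\times[0,1]$ along $w\times\{1\}$, using the Seifert framings from $Y$. The resulting smooth manifold $X$ is contractible, because it is homotopy equivalent to a wedge of circles with one 2-cell attached along each circle. Its boundary is $H'\cup H'_w$, where $H'_w$ is the result of the surgery on $w$ in $H'$.

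Let $V$ be the exterior of the slice disks in $\Delta$. Its boundary is $H\cup H'_w$. It has the homology of a wedge of $d$ circles, generated by the meridians of $w$. The map $H_1(H)\to H_1(V)$ is given by linking numbers with $w$. It is an isomorphism, since $w$ is a basis of $H_1(H')$ and the linking pairing between $H_1(H)$ and $H_1(H')$ is unimodular. Hence $H_*(V,H)=0$.

It follows that $(Y\times[0,1])\cup_{H\times\{1\}}V$ is an integral homology cobordism from $Y$ to $H'\cup H'_w=\partial X$. It contains the locally flat annulus $K\times[0,1]$. ∎

This completes the proof of Theorem C.

**Proof of Theorem A.** Take a knot from Theorem B with $n\ge2g$ and apply Proposition 5.1. The number $g^{\rm top}_{PL}$ depends only on the class in $\widehat{\mathcal C}^{\rm top}$. ∎

## 6. Proof of Theorem D

We pass between patterns and knots in homology spheres as in [Le, DR]. Let $P\cup O$ be the two-bridge link of fraction $14/3$. Its components are unknots with linking number one.

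Let $x$ and $y$ be the standard meridians of $P$ and $O$. The two-bridge presentation [BZ, Chapter 12] of the link group is $\langle x,y\mid xw=wx\rangle$, where
$$w=y^{\epsilon_1}x^{\epsilon_2}\cdots y^{\epsilon_{13}}=(yx)^2(yxyxy)^{-1}(xy)^2,\qquad\epsilon_i=(-1)^{\lfloor3i/14\rfloor}.$$
The Seifert longitudes are $\ell_P=wx^{-2}$ and $\ell_O=\bar wy^{-2}$, where $\bar w$ is $w$ with $x$ and $y$ exchanged. In homology, $\ell_P=y$ and $\ell_O=x$. Putting $u=yx$, we have the following identities in the free group:
$$wx=u^2(yu^2y)^{-1}u^3,\qquad y^2\bar wy=(yu^2y)\,u^{-3}\,(yu^2y). \tag{6.1}$$

Let $E$ be obtained from the link exterior by filling the boundary torus of $P$ along $\ell_Px^3=wx$. The relation $wx=1$ implies $xw=wx$. So by (6.1),
$$\pi_1E=\langle y,u\mid yu^2y=u^5\rangle=\langle y,u\mid(yu^2)^2=u^7\rangle .$$
In $H_1(E)$ we have $y=-3x$, so $H_1(E)=\mathbb Z$ is generated by $x=\ell_O$. Hence $E$ is the exterior of a knot $K$ in a homology sphere $Y$. Up to sign, its meridian and longitude are
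$$\mu=\ell_O,\qquad\lambda=y\ell_O^3 .$$

By (6.1) again, in $\pi_1E$ we have
$$\mu^{-14}\lambda^5=\ell_Oy^5=y^2\bar wy=u^7 .$$
Filling $E$ along this slope therefore gives a manifold with fundamental group $\mathbb Z/2*\mathbb Z/7$. By the Kneser–Stallings theorem and geometrization, it is a connected sum of lens spaces of orders 2 and 7. So $K$ has type $(2,7;\pm5)$. By (II) and Theorem 4.2,
$$g^{\rm top}_{PL}(Y,K)\ge1. \tag{6.2}$$

The exterior of $O$ is a solid torus with meridian $\mu$. Identify it with $S^1\times D^2$ so that $\lambda$ is the preferred longitude. Then $P$ is a pattern of winding number one. Up to mirror image, it is the Mazur pattern of [Le] with three full twists.

Let $J\subset S^3$ be any knot, with exterior $E_J$. In the link exterior, $\ell_Px^3$ is homologous to $\lambda$, and $\lambda$ bounds in $E_J$. So $\ell_Px^3$ is the Seifert longitude of $P(J)$. Therefore zero surgery on $P(J)$ is $E\cup E_J$, with $\mu$ glued to the meridian of $J$.

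Suppose $P(J)$ bounds a locally flat disk in a $\mathbb Z/2$-homology ball. The exterior $V$ of the disk has boundary $E\cup(T^2\times[0,1])\cup E_J$. It is a $\mathbb Z/2$-homology circle generated by $x$, so $H_*(V,E;\mathbb Z/2)=0$.

Attach $S^1\times D^2\times[0,1]$ to $V$ along $T^2\times[0,1]$, so that $\mu$ bounds the disks. The result is a $\mathbb Z/2$-homology cobordism from $Y$ to $S^3$. It contains the locally flat annulus $S^1\times\{0\}\times[0,1]$, which joins $K$ to a knot in $S^3$. This contradicts (6.2). ∎

## References

- [Ak] S. Akbulut, *A solution to a conjecture of Zeeman*, Topology 30 (1991).
- [AK] S. Akbulut and R. Kirby, *Mazur manifolds*, Michigan Math. J. 26 (1979).
- [BJ] D. Borisov and D. Joyce, *Virtual fundamental classes for moduli spaces of sheaves on Calabi–Yau four-folds*, Geom. Topol. 21 (2017).
- [BZ] G. Burde and H. Zieschang, *Knots*, de Gruyter.
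- [CF] P. Conner and E. Floyd, *Differentiable Periodic Maps*, Springer, 1964.
- [D1] C. W. Davis, *Topological concordance of knots in homology spheres and the solvable filtration*, J. Topol. 13 (2020).
- [D2] C. W. Davis, *Whitney tower concordance and knots in homology spheres*, arXiv:2303.14509.
- [DHST] I. Dai, J. Hom, M. Stoffregen and L. Truong, *Homology concordance and knot Floer homology*, arXiv:2110.14803.
- [DOP] C. W. Davis, P. Orson and J. Park, *The relative Whitney trick and its applications*, Selecta Math. 28 (2022); arXiv:2104.06449.
- [DR] C. W. Davis and A. Ray, *Satellite operators as group actions on knot concordance*, Algebr. Geom. Topol. 16 (2016).
- [Du] J. Dupont, *Curvature and Characteristic Classes*, Lecture Notes in Math. 640, Springer, 1978.
- [FQ] M. Freedman and F. Quinn, *Topology of 4-Manifolds*, Princeton, 1990.
- [FS] R. Fintushel and R. Stern, *Pseudofree orbifolds*, Ann. of Math. 122 (1985).
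- [He] W. Heil, *Elementary surgery on Seifert fiber spaces*, Yokohama Math. J. 22 (1974).
- [HLL] J. Hom, A. S. Levine and T. Lidman, *Knot concordance in homology cobordisms*, Duke Math. J. 171 (2022); arXiv:1801.07770.
- [HSZ] J. Hom, M. Stoffregen and H. Zhou, *PL-genus of surfaces in homology balls*, arXiv:2301.04729.
- [Kl] E. Klassen, *Representations of knot groups in SU(2)*, Trans. Amer. Math. Soc. 326 (1991).
- [KS] R. Kirby and L. Siebenmann, *On the triangulation of manifolds and the Hauptvermutung*, Bull. Amer. Math. Soc. 75 (1969).
- [Le] A. S. Levine, *Nonsurjective satellite operators and piecewise-linear concordance*, Forum Math. Sigma 4 (2016); arXiv:1405.1125.
- [OT] J. Oh and R. Thomas, *Counting sheaves on Calabi–Yau 4-folds, I*, Duke Math. J. 172 (2023).
- [Z1] H. Zhou, *Homology concordance and an infinite rank free subgroup*, arXiv:2009.05145.
- [Z2] H. Zhou, *On homology concordance in contractible manifolds and two bridge links*, arXiv:2306.11001.
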